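# One transition density determines a diffusion: aliasing and minimax rates in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what the transition density $p_t$ at a single time reveals about an elliptic diffusion, without assuming reversibility. On a closed manifold it always determines the diffusion matrix, and we describe all drifts compatible with it. On $\mathbb R^d$ it determines the whole equation when the drift is sublinear, and this growth condition is sharp. On the torus we prove a sharp Nyquist theorem and a two-sided Lipschitz stability estimate. For coefficients of smoothness $s$, these give the minimax rate $N^{-s/(2s+d)}$ for the transition density and, on an open dense set of parameters, the minimax rate $N^{-s/(2s+d+4)}$ for the coefficients.

## 1. Introduction

Consider the equation $dX_r=b(X_r)\,dr+\sigma(X_r)\,dW_r$, with generator
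$$L=\sum a^{ij}\partial_i\partial_j+\sum b^i\partial_i,\qquad a=\tfrac12\sigma\sigma^\top>0 .$$
Write $P_r$ for its semigroup and $p_r$ for its transition density. Fix a lag $t>0$.

Comte and Marie [7] estimate $p_t$ from continuously observed scalar paths, treating it as a generic smooth function of two variables. They leave discrete observations and higher dimensions open. For a process observed at lag $t$, the kernel $p_t$ carries all the available information. Two questions are therefore basic.

1. Does $p_t$ determine the diffusion, and hence $p_r$ at the other times?
2. How accurately can $p_r$, $a$ and $b$ be estimated?

### 1.1 Previous results

The first question is the *aliasing problem*. Phillips [18] and Hansen and Sargent [12] showed that identification can fail for linear equations. Hansen and Scheinkman [13] showed that it holds among reversible processes, where $L=t^{-1}\log P_t$ by the spectral theorem. Nickl [17] proved injectivity and stability for $L=\operatorname{div}(f\nabla)$. Alberola, Aroua and Caro [2] recover a zeroth-order coefficient when the principal part is the known Laplacian.

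Without reversibility, the imaginary parts of the eigenvalues of $L$ are seen only modulo $2\pi/t$. I know of no earlier result deciding, for general nonlinear diffusions, even whether $a$ is determined.

On the second question, the best results I know for $N$ observations at a fixed lag concern reversible diffusions.

* Gobet, Hoffmann and Reiß [9] found the minimax rates for the coefficients when $d=1$.
* Löffler and Picard [15] estimate $p_t$ at rate $N^{-s/(2s+d)}$ times a power of $\log N$. They ask whether this is sharp for diffusions, and whether non-reversible diffusions can be treated.
* For reflected diffusions generated by $\operatorname{div}(f\nabla)$ with scalar $f\in H^k$, Nickl [17] and Alberti, Barnes, Jambhale and Nickl [3] obtain optimal rates for $P_t$. For $f$ itself, [3] gives $N^{-(k-1)/(2k+2+d)}$ in $L^1$.

### 1.2 Identification

**Theorem 1.** *Fix $t>0$ and $d\ge1$.*

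**(a)** *Consider the equations on $\mathbb R^d$ such that $a\in C^4$ is uniformly elliptic and bounded together with its first two derivatives, and $b\in C^3$ is Lipschitz with $b(x)=o(|x|)$. Within this class, $p_t$ determines $(a,b)$.*

**(b)** *The same holds within the following class. The matrix $a\in C^3$ is bounded and uniformly elliptic, there is a positive invariant probability density $\mu\in C^3$, and the non-reversible part $b-\mu^{-1}\operatorname{div}(\mu a)$ of the drift is $C^3$ and $o(|x|)$.*

**(c)** *On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, let two distinct pairs $(a_j,b_j)\in C^4\times C^3$ have the same $p_t$, and hence the same invariant law $\mu$. Then $a_1=a_2$ and*
$$t\int(b_2-b_1)\,d\mu\in\mathbb Z^d\setminus\{0\}.$$
*In particular, $p_t$ determines $(a,b)$ among the pairs with $\max_i\|b^i\|_\infty<1/(2t)$.*

**(d)** *The bound $1/(2t)$ is sharp. For $d\ge2$, statements (a) and (b) fail if $o(|x|)$ is replaced by $O(|x|)$, and then even $a$ is not determined.*

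Theorem 1 follows from a classification of aliases. Let $(M,g_0)$ be a connected complete Riemannian manifold without boundary. Fix $o\in M$ and put $\varrho=1+\operatorname{dist}(o,\cdot)$. A generator defines a metric $g=a^{-1}$. Given a measure $\mu$ with positive density, write
$$L=\operatorname{div}_\mu\nabla_g+v,$$
where $v$ is a vector field. Call $L$ *tame with respect to $\mu$* if

* $g$, $v$ and the density of $\mu$ are $C^3$;
* $C^{-1}g_0\le g\le Cg_0$ for some $C$;
* $|v|=o(\varrho)$ and $\operatorname{div}_\mu v=o(\varrho^2)$ at infinity.

We always use the minimal diffusion, killed if it explodes. Let $\mathcal L_{\rm vol}$ consist of the generators that are tame with respect to their own Riemannian volume. Let $\mathcal L_{\rm inv}$ consist of those that are tame with respect to an invariant probability measure. On a closed manifold, every generator with $a\in C^4$ and $b\in C^3$ lies in $\mathcal L_{\rm vol}$.

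**Theorem 2.** *Let $L_1,L_2$ both lie in $\mathcal L_{\rm vol}$, or both in $\mathcal L_{\rm inv}$. They have the same transition operator at time $t$ if and only if*
$$L_1=L^\circ+Z_1,\qquad L_2=L^\circ+Z_2,\qquad \exp(tZ_1)=\exp(tZ_2),$$
*for a diffusion generator $L^\circ$ and complete vector fields $Z_1,Z_2$ whose flows preserve $L^\circ$.*

*In that case $a_1=a_2$. Moreover $L_1=L_2$, unless $(M,g)$ admits a nontrivial isometric circle action.*

So the only possible aliasing is the wagon-wheel effect: a rigid rotation along an exact symmetry.

### 1.3 Stability and minimax rates

Fix an integer $s\ge5$ and $B>1$. Let $\mathcal T$ be the set of $\theta=(a,b)$ on $\mathbb T^d$ such that $a\ge B^{-1}I$ and all entries, with their weak derivatives up to order $s$, are bounded by $B$. It is compact in the uniform topology, which coincides on $\mathcal T$ with the $C^{4,1/2}$ topology. For $0<\beta<1/(2t)$, define the *Nyquist class*
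$$\mathcal T_\beta=\{\theta\in\mathcal T:\max_i\|b^i\|_\infty\le\beta\}.$$

Lemma 10 fixes a number $\ell=\ell(d,s,B)$. Call $\theta$ *regular* if no two eigenvalues of $L_\theta$ with real part at least $-\ell$ differ by a nonzero integer multiple of $2\pi i/t$.

Call compact sets $K\subset\Theta\subset\mathcal T$ an *admissible pair* if $\theta\mapsto p_{t,\theta}$ is injective on $\Theta$ and every point of $K$ is regular. For $\theta'-\theta=(\dot a,\dot b)$, put
$$\|\theta'-\theta\|_*=\|\dot a\|_{H^{-2}}+\|\dot b\|_{H^{-2}}+\|\operatorname{div}\dot a\|_{H^{-2}}+\|\operatorname{div}(\operatorname{div}\dot a-\dot b)\|_{H^{-2}} .$$

**Theorem 3.** **(a)** *The regular parameters form an open dense subset of $\mathcal T$ and of each $\mathcal T_\beta$. The following pairs are admissible:*

* *$\Theta=\mathcal T_\beta$, with $K$ any compact set of regular points in it;*
* *$K=\Theta=\mathcal T_{\rm rev}$, the set of reversible parameters;*
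* *$K=\Theta=\mathcal T$, if $t\le t_0(d,s,B)$.*

**(b)** *For every admissible pair there is $C$ such that, for all $\theta\in K$ and $\theta'\in\Theta$,*
$$C^{-1}\|\theta'-\theta\|_*\le\|p_{t,\theta'}-p_{t,\theta}\|_{L^2}\le C\|\theta'-\theta\|_*,\tag{1}$$
$$\|\theta'-\theta\|_{H^{-2}}\le C\|P_{t,\theta'}-P_{t,\theta}\|_{H^2\to L^2}.\tag{2}$$

We observe either $N$ independent copies of $(X_0,X_t)$, or one path $X_0,X_t,\dots,X_{Nt}$. In both cases $X_0$ has a fixed density, bounded above and away from zero.

**Theorem 4.** **(a)** *There is a least squares estimator $\hat p$ with*
$$\sup_{\theta\in\mathcal T}\mathbb E_\theta\|\hat p-p_{t,\theta}\|_{L^2}^2\le CN^{-2s/(2s+d)}.$$

**(b)** *For every admissible pair there is an estimator $\hat\theta\in\Theta$, not depending on $K$, such that for every $r>0$*
$$\sup_{\theta\in K}\mathbb E_\theta\|\hat\theta-\theta\|_{L^2}^2\le CN^{-2s/(2s+d+4)},\qquad 
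\sup_{\theta\in K}\mathbb E_\theta\|p_{r,\hat\theta}-p_{r,\theta}\|_{L^2}^2\le C_rN^{-2s/(2s+d)} .$$

**(c)** *On any nonempty open subset of $\mathcal T$, and on $\mathcal T_{\rm rev}$, no estimator achieves a better uniform rate for $p_r$, for $b$, or, when $d\ge2$, for $a$.*

**(d)** *In the submodel $L=\operatorname{div}(f\nabla)$, where $f$ has $k=s+1$ bounded derivatives, the minimax rate for $f$ in $L^2$ norm is $N^{-k/(2k+2+d)}$.*

Thus the transition density at an unobserved time $r<t$ can be estimated as fast as at the observed time. For $d\ge2$, the diffusion matrix is ill-posed of degree two, compared with degree one in [9]. Part (d) improves, in the periodic setting, the exponent of [3] to the optimal one.

**Scope.** The rates are proved on the torus and for known $s$. I do not determine the rate for the coefficients at non-regular parameters. I make no claim about the cost of computing $\hat\theta$.

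## 2. The diffusion matrix is identified

Replacing $L$ by $tL$, we take $t=1$ in this section and in §3.1. Let
$$\mathbb C_+=\{\operatorname{Re}z>0\},\qquad D_R=\{z:|z|^2<R\operatorname{Re}z\}.$$
The discs $D_R$ are tangent to the imaginary axis at $0$, and they exhaust $\mathbb C_+$.

If two semigroups agree at time $1$, then $P^1_{z+1}P^2_w=P^1_zP^2_{w+1}$. The next lemma carries this relation down to infinitesimal times, where the diffusion matrix is visible. Its proof uses a family of analytic discs, as in Hartogs' continuity principle.

**Lemma 5.** *Let $F_h$, $0<h<1$, be holomorphic on $\mathbb C_+^2$. Let $\nu$ be a finite positive measure, and let $q_1,q_2$ be bounded real measurable functions. Assume:*

1. *$F_h(z+1,w)=F_h(z,w+1)$ on $\mathbb C_+^2$;*
2. *$\sup_h\sup_{D_R^2}|F_h|<\infty$ for every $R$;*
3. *$F_h(hz,hw)\to\int e^{-zq_1-wq_2}\,d\nu$ as $h\to0$, for all real $z,w>0$.*

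*Then $q_1=q_2$ $\nu$-almost everywhere.*

*Proof.* Since $hD_R\subset D_R$, Montel's theorem shows that the convergence in assumption 3 is locally uniform on $\mathbb C_+^2$.

*Step 1: extension.* Let $\Omega$ be the set of $(z,w)$ such that $(z+k,w-k)\in\mathbb C_+^2$ for some $k\in\mathbb Z$. The possible $k$ are consecutive integers. By assumption 1, the value $F_h(z+k,w-k)$ does not depend on the choice of $k$.

Hence $F_h$ extends holomorphically to $\Omega$, and the family is uniformly bounded on compact subsets of $\Omega$. Note that $\Omega$ contains $\{\operatorname{Re}(z+w)>1\}$.

*Step 2: the discs.* Fix $\varepsilon\in(0,1)$ and put $\Lambda=4/\varepsilon$. On the rectangle $Q=[0,\Lambda]+i[-\Lambda,\Lambda]$, define for $\alpha\ge0$
$$\gamma_\alpha(\zeta)=\big(\alpha+\zeta-\zeta^2/\Lambda^2,\ \ \alpha-(1-\varepsilon)\zeta-\zeta^2/\Lambda^2\big).$$
For $\zeta=x+iy\in Q$, the sum of the two coordinates has real part
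$$2\alpha+\frac{4x}{\Lambda}+\frac{2(y^2-x^2)}{\Lambda^2}\ \ge\ 2\alpha+\frac{2x}{\Lambda}+\frac{2y^2}{\Lambda^2}.\tag{3}$$
This is at least $2$ on the three sides $x=\Lambda$ and $y=\pm\Lambda$. For $\alpha\in[0,1]$, these sides are therefore mapped into a fixed compact subset of $\Omega$.

On the side $x=0$, both coordinates have real part $\alpha+y^2/\Lambda^2$ and imaginary part at most $|y|$ in modulus. For $0<\alpha\le1$, they therefore lie in $D_{3+\Lambda^2}$.

It follows that $\gamma_\alpha(\partial Q)\subset\Omega$ for all $\alpha>0$, and that
$$|F_h\circ\gamma_\alpha|\le C_0\quad\text{on }\partial Q\qquad(0<\alpha\le1),\tag{4}$$
with $C_0$ independent of $h$ and $\alpha$.

*Step 3: continuation in $\alpha$.* Let $\mathscr A\subset C(\partial Q)$ be the closed subspace of functions that extend continuously to $Q$ and holomorphically to its interior. The map $\alpha\mapsto F_h\circ\gamma_\alpha|_{\partial Q}$ is real analytic from $(0,\infty)$ to $C(\partial Q)$.

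For $\alpha>1/2$ it takes values in $\mathscr A$, because then $\gamma_\alpha(Q)\subset\Omega$ by (3). Applying the functionals that annihilate $\mathscr A$, we see that it takes values in $\mathscr A$ for every $\alpha>0$.

Let $G_h$ be the extension to $Q$ obtained for $\alpha=h$. By (4) and the maximum principle, $|G_h|\le C_0$.

For $|\zeta|<h/2$ we have $\gamma_h(\zeta)\in\mathbb C_+^2$. The functions $G_h$ and $F_h\circ\gamma_h$ agree on the vertical diameter of this disc. By Schwarz reflection they agree on its right half.

*Step 4: the limit.* For real $0<\xi<1/2$ we now get
$$G_h(h\xi)\longrightarrow E(\xi):=\int e^{-q_1-q_2}\,e^{-\xi(q_1-(1-\varepsilon)q_2)}\,d\nu .$$
The function $E$ is entire, and the rectangles $Q/h$ exhaust $\mathbb C_+$. By Montel's theorem, $|E|\le C_0$ on all of $\mathbb C_+$.

Letting $\xi\to+\infty$ gives $q_1\ge(1-\varepsilon)q_2$ almost everywhere. Let $\varepsilon\to0$, and then exchange the roles of $z$ and $w$. ∎

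We next verify assumptions 2 and 3 for diffusions, by the weighted energy method (see [11]). Write $\langle f,f'\rangle=\int ff'\,d\mu$ for the bilinear pairing, and $\dagger$ for transposition with respect to it. Norms are those of $L^2(\mu)$.

**Lemma 6.** *Let $L$ be tame with respect to $\mu$, and let $K\subset M$ be compact. The following statements hold for $P$ and for $P^\dagger$.*

**(a)** *If $u\in L^2$ is supported in $K$, then $r\mapsto P_ru$ extends holomorphically to $\mathbb C_+$. For every $R$ there are $\kappa,C>0$, independent of $u$, such that*
$$\|e^{\kappa\varrho^2}P_zu\|\le C\|u\|\qquad(z\in D_R).$$

**(b)** *Let $u_h=\chi e^{iS/\sqrt h}$, with $\chi\in C^2$ supported in $K$ and $S\in C^3$ real. Put $q=|\nabla S|_g^2$. For some $\kappa>0$ and each fixed $r>0$,*
$$\|e^{\kappa\varrho^2}(P_{hr}u_h-e^{-rq}u_h)\|=O(\sqrt h).$$

*Proof.* (a) First kill the process on leaving a relatively compact smooth domain $O\supset K$. The killed semigroup $P^O$ is generated by the form
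$$\mathfrak q(f,f')=\int\big(g(\nabla f,\nabla\bar f')-(vf)\bar f'\big)\,d\mu\quad\text{on }H_0^1(O).$$
It is holomorphic on $\mathbb C_+$ because $v$ is bounded on $O$. For its transpose, $(vf)\bar f'$ is replaced by $f\,(v\bar f')$.

Fix $z\in D_R$, so that also $|z|<R$. For $0\le\tau\le1$ put
$$f=P^O_{\tau z}u,\qquad \psi=(2-\tau)\kappa\varrho^2,\qquad m=2|\nabla\psi|+|v|.$$
Using $8|v||\nabla\psi|\le m^2$, we obtain for either form
$$\begin{aligned}
\tfrac12\tfrac d{d\tau}\|e^\psi f\|^2
&=-\int\kappa\varrho^2e^{2\psi}|f|^2\,d\mu-\operatorname{Re}\big[z\,\mathfrak q(f,e^{2\psi}f)\big]\\
&\le\int e^{2\psi}\Big(-\kappa\varrho^2|f|^2-\operatorname{Re}z\,|\nabla f|^2+|z|m|f||\nabla f|+\tfrac R4m^2|f|^2\Big)d\mu\\
&\le\int e^{2\psi}\big(-\kappa\varrho^2+4R|\nabla\psi|^2+R|v|^2\big)|f|^2\,d\mu .
\end{aligned}$$
Let $c_0$ bound $|\nabla\varrho|_g$, and choose $\kappa=1/(128Rc_0^2)$. Then $4R|\nabla\psi|^2\le\kappa\varrho^2/2$. Since $|v|=o(\varrho)$, we also have $R|v|^2\le\kappa\varrho^2/2+C$. Gronwall's inequality gives the required bound, uniformly in $O$.

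For $u\ge0$ and real $z$, the functions $P_z^Ou$ increase to $P_zu$ as $O\uparrow M$. The same holds for the transposes. Vitali's theorem and Fatou's lemma complete the proof of (a).

(b) Put $f_r=e^{-rq}u_h$. Then $(hL-\partial_r)f_r$ is supported in $K$ and is uniformly $O(\sqrt h)$ for bounded $r$. The same is true with $L^\dagger$. Apply (a) in Duhamel's formula
$$P_{hr}u_h-f_r=\int_0^rP_{h(r-r')}(hL-\partial_{r'})f_{r'}\,dr' .\qquad∎$$

**Proposition 7.** *Let $L_j$ be tame with respect to $\mu_j$, for $j=1,2$. Let $\phi$ be a $C^3$ diffeomorphism of $M$, and put $Tf=f\circ\phi$. Suppose that $P^1_1T=TP^2_1$, and that*
$$e^{-\kappa\varrho^2}T:L^2(\mu_2)\to L^2(\mu_1)\quad\text{is bounded for every }\kappa>0.\tag{5}$$
*Then $\phi^*g_2=g_1$.*

*Proof.* Take smooth real functions $\chi$ and $S$, with $\chi$ compactly supported. Let $u_h=\chi e^{iS/\sqrt h}$, and set
$$F_h(z,w)=\int\big(P_z^{1\dagger}T\bar u_h\big)\big(TP^2_wu_h\big)\,d\mu_1 .$$
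By Lemma 6(a) and (5), the functions $F_h$ are holomorphic and satisfy assumption 2 of Lemma 5.

For real $z,w>0$ we have $F_h(z,w)=\int(T\bar u_h)\,P^1_zTP^2_wu_h\,d\mu_1$. So assumption 1 holds for real arguments, and then everywhere by analytic continuation.

Lemma 6(b) gives assumption 3, with
$$\nu=(\chi\circ\phi)^2\mu_1,\qquad q_1=|\nabla(S\circ\phi)|^2_{g_1},\qquad q_2=|\nabla S|_{g_2}^2\circ\phi .$$
Hence $q_1=q_2$ wherever $\chi\circ\phi\ne0$. Since $\chi$ and $S$ are arbitrary, $\phi$ is an isometry. ∎

## 3. Classification of aliases

We use three classical facts about a $C^3$ metric on a connected manifold [6, 14].

* A Killing field is determined by its 1-jet at one point.
* Isometries are $C^4$.
* The complete Killing fields form the Lie algebra of the isometry group.

### 3.1 Proof of Theorem 2

Suppose that the flow of $Z$ preserves $L^\circ$, and let $X^\circ$ be the $L^\circ$-diffusion. By Itô's formula, $\exp(rZ)(X_r^\circ)$ is the $(L^\circ+Z)$-diffusion. Therefore
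$$P_r^{L^\circ+Z}u=P_r^\circ\big(u\circ\exp(rZ)\big).\tag{6}$$
This proves sufficiency. For necessity, assume $P_1^1=P_1^2=:P$.

**Step 1: the metrics agree.** In $\mathcal L_{\rm vol}$ the measures $\mu_1,\mu_2$ are comparable. In $\mathcal L_{\rm inv}$ they are equal, because a kernel with positive density has at most one invariant probability measure.

Proposition 7 with $\phi=\mathrm{id}$ gives $g_1=g_2=:g$. Thus $\mu_1=\mu_2=:\mu$ in both cases, and $V=L_2-L_1=v_2-v_1$ is a vector field. Since $|V|=o(\varrho)$, its flow $\phi_\tau$ is complete. Write $T_\tau f=f\circ\phi_\tau$.

**Step 2: $V$ is a Killing field.** Each generator commutes with $P$, the relation exploited in [13]. That is, $\langle PL_ju,u'\rangle=\langle Pu,L_j^\dagger u'\rangle$ for $u,u'\in C_c^2$. Subtracting gives
$$\langle PVu,u'\rangle=\langle Pu,V^\dagger u'\rangle\qquad(u,u'\in C_c^2).\tag{7}$$
The operators $T_\tau$ and $T_\tau^\dagger$ preserve $C_c^2$. Hence (7) gives
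$$\frac d{d\tau}\langle PT_\tau u,T^\dagger_{-\tau}u'\rangle=0,$$
so $PT_\tau=T_\tau P$. Conversely, this commutation implies (7) by differentiation.

The Jacobian of $\phi_\tau$ with respect to $\mu$ is $\exp\int_0^\tau(\operatorname{div}_\mu V)\circ\phi_{\tau'}\,d\tau'$. By Gronwall's inequality, $\varrho\circ\phi_{\tau'}\le C\varrho$ for bounded $\tau'$. So the Jacobian is $\exp(o(\varrho^2))$, and $T_\tau$ satisfies (5).

Proposition 7, with both generators equal to $L_1$, now shows that $\phi_\tau$ is an isometry.

Moreover $\operatorname{div}_\mu V=0$. In $\mathcal L_{\rm vol}$ this holds because $V$ is Killing. In $\mathcal L_{\rm inv}$ it holds because invariance of $\mu$ gives $\operatorname{div}_\mu v_j=0$.

**Step 3: a Lie algebra of symmetries.** Let $\mathfrak g$ be the space of $C^3$ Killing fields $Z$ that satisfy $\operatorname{div}_\mu Z=0$, $|Z|=o(\varrho)$ and (7). It is finite-dimensional and contains $V$. Put $\mathfrak h=\mathfrak g+\mathbb Rv_1$.

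For $Z\in\mathfrak g$, the map $\phi=\exp(\tau Z)$ preserves $g$, $\mu$ and $P$. Hence $\phi^*\mathfrak g=\mathfrak g$. Also, $\phi^*L_1$ lies in the same class as $L_1$ and has the same $P$. Steps 1 and 2, applied to this pair, give $\phi^*v_1-v_1\in\mathfrak g$.

Differentiating in $\tau$ gives $[\mathfrak g,\mathfrak h]\subset\mathfrak g$ and $\exp(\tau Z)^*=e^{\tau\operatorname{ad}Z}$ on $\mathfrak h$.

The orbits of a Killing field have constant speed. Thus, for $Y\in\mathfrak h$ and fixed $x$,
$$\big|(e^{\tau\operatorname{ad}Z}Y)(x)\big|_g=\big|Y(\exp(\tau Z)x)\big|_g=o(|\tau|)\qquad(|\tau|\to\infty).$$
Evaluation at suitable finitely many points defines a norm on $\mathfrak h$. Therefore $\|e^{\tau\operatorname{ad}Z}\|=o(|\tau|)$. It follows that *$\operatorname{ad}Z$ is semisimple on $\mathfrak h$, with imaginary spectrum, for every $Z\in\mathfrak g$.* In particular, it vanishes whenever it is nilpotent.

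Let $\mathfrak n\subset\mathfrak r$ be the nilradical and the radical of $\mathfrak g$. Recall that $[\mathfrak g,\mathfrak r]\subset\mathfrak n$ [5]. For $Z\in\mathfrak n$, the map $\operatorname{ad}Z$ is nilpotent on $\mathfrak h$, hence zero. For $Z\in\mathfrak r$, it maps $\mathfrak h\to\mathfrak g\to\mathfrak n\to0$, so again it is zero.

By Levi's theorem, $\mathfrak g=\mathfrak r\oplus\mathfrak k$, where $\mathfrak r$ is central in $\mathfrak h$ and $\mathfrak k=[\mathfrak g,\mathfrak g]$ is semisimple. The Killing form of $\mathfrak k$ is nonpositive and nondegenerate, so $\mathfrak k$ is compact.

**Step 4: conclusion.** Every derivation of $\mathfrak k$ is inner. Choose $Z_1\in\mathfrak k$ with $\operatorname{ad}v_1=\operatorname{ad}Z_1$ on $\mathfrak k$. Then $v_1-Z_1$ commutes with all of $\mathfrak g$. So $L^\circ=L_1-Z_1$ is tame and is preserved by every flow in $\mathfrak g$.

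Put $Z_2=Z_1+V$. By (6),
$$P_1^\circ\big(u\circ\exp Z_1-u\circ\exp Z_2\big)=0\qquad(u\in C_c).$$
The operator $P_1^\circ$ is injective on $C_c$. Indeed, if $P_1^\circ f=0$, then $P_r^\circ f=0$ for $r\ge1$, hence for all $r>0$ by Lemma 6(a), and so $f=0$. We conclude that $\exp Z_1=\exp Z_2$.

Finally, there are two cases.

* If $\mathfrak k\ne0$, it generates a compact group of isometries by Weyl's theorem. It therefore contains a nonzero field with periodic flow.
* If $\mathfrak k=0$, then $Z_1=0$ and $\exp V=\mathrm{id}$.

In either case, $L_1\neq L_2$ yields a nontrivial isometric circle action. ∎

### 3.2 Proof of Theorem 1

We need an elementary version of Newman's theorem on periodic transformations [16].

**Lemma 8.** *Let $Z$ be a Killing field of a $C^3$ metric on $\mathbb R^d$. If $Z(x)=o(|x|)$ and the flow of $Z$ is periodic, then $Z=0$.*

*Proof.* Let $T$ be a period, and put $\Phi(x)=T^{-1}\int_0^T\exp(\tau Z)x\,d\tau$. This map is constant on orbits, so $D\Phi\cdot Z=0$.

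Also $\Phi(x)=x+o(|x|)$, so $\Phi$ is onto by Brouwer's theorem. By Sard's theorem, $D\Phi$ is invertible on some nonempty open set. On that set $Z$ vanishes, and hence it vanishes everywhere. ∎

**(a), (b).** Take $g_0$ to be Euclidean. In (a), let $\mu$ be the Riemannian volume. Then $v-b$ is bounded with bounded derivative, so $v=o(|x|)$ and $\operatorname{div}_\mu v=O(1+|x|)$. Thus the class in (a) lies in $\mathcal L_{\rm vol}$. The class in (b) lies in $\mathcal L_{\rm inv}$.

In Step 4 above, Lemma 8 rules out $\mathfrak k\neq0$. Hence the flow of $V$ is periodic, and Lemma 8 gives $V=0$.

**(c).** Vector fields on $\mathbb T^d$ lift to bounded fields on $\mathbb R^d$. The same argument, applied to the lift of $\mathfrak k$, gives $\mathfrak k=0$. So $\exp(tV)=\mathrm{id}$ on $\mathbb T^d$, where $V=b_2-b_1\ne0$.

At time $t$, the lifted flow is translation by some $k\in\mathbb Z^d$, and $k\ne0$ by Lemma 8. For every $x$ we have $k=\int_0^tV(\phi_\tau x)\,d\tau$. The flow commutes with $P_t$, so it preserves the invariant law. Integrating against that law gives $k=t\int V\,d\mu$.

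**(d).** On the torus, take $a=I$ and $b=\pm e_1/(2t)$. On $\mathbb R^2$, put
$$M_c=I+\frac{2\pi}t\begin{pmatrix}0&-c\\1/c&0\end{pmatrix},\qquad a_c=\frac{M_c+M_c^\top}2,\qquad b_c(x)=-M_cx .$$
For $c$ near $1$, the matrices $a_c$ are distinct and positive definite. We have $e^{-tM_c}=e^{-t}I$ and
$$\int_0^te^{-rM_c}\,2a_c\,e^{-rM_c^\top}dr=I-e^{-tM_c}e^{-tM_c^\top}.$$
So all these equations have transition law $\mathcal N(e^{-t}x,(1-e^{-2t})I)$ at time $t$, and invariant law $\mathcal N(0,I)$. This is the linear aliasing of [12, 18]. For $d>2$, add independent Ornstein–Uhlenbeck coordinates. ∎

## 4. Stability

From now on we work on $\mathbb T^d$, and $\dagger$ refers to Lebesgue measure. Let $A_\theta$ denote either $L_\theta$ or $L_\theta^\dagger$, written in non-divergence form. The two operators have the same eigenvalues. Their coefficients are bounded in $W^{s-2,\infty}$ and depend continuously on $\theta$ in $C^{2,1/2}$.

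We use the following standard facts, with constants uniform over $\mathcal T$.

**(S1)** $A_\theta$ generates an analytic semigroup on $L^2$ with domain $H^2$, and on $H^{-2}$ with domain $L^2$. For $r>0$, the operator $e^{rA_\theta}$ is norm continuous in $\theta$. The spectrum is discrete and lies in $\{|\operatorname{Im}\lambda|\le C-\operatorname{Re}\lambda\}$. Off the spectrum, $\lambda-A_\theta:C^{4,1/2}\to C^{2,1/2}$ is an isomorphism [8].

**(S2)** For $r$ in a compact subset of $(0,\infty)$, we have $c\le p_r\le C$ [4]. For such $r$, the kernel of $e^{rA_\theta}$ and its $r$-derivative are bounded in $C^4$ in the first space variable. For smooth $u$, we have $e^{rA_\theta}u\to u$ in $C^2$ as $r\to0$. The last two statements are parabolic Schauder estimates [8].

**(S3)** For $r>0$, the operators $P_r:L^2\to H^{s+2}$ and $P_r^\dagger:L^2\to H^s$ are bounded. This follows from analyticity and elliptic regularity.

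**(S4)** The root functions (generalized eigenfunctions) of $A_\theta$ span a dense subspace of $L^2$. This is Keldysh's theorem [1, 10].

Given $\theta,\theta'$, let $\eta$ and $\eta^\dagger$ be the coefficient vectors of $L_{\theta'}-L_\theta$ and of its transpose:
$$\eta=(\dot a,\dot b,0),\qquad\eta^\dagger=\big(\dot a,\ 2\operatorname{div}\dot a-\dot b,\ \operatorname{div}(\operatorname{div}\dot a-\dot b)\big).$$
Then $\|\theta'-\theta\|_*\asymp\|\eta\|_{H^{-2}}+\|\eta^\dagger\|_{H^{-2}}$. Recall that multiplication by a $C^2$ function is bounded on $H^{-2}$.

**Lemma 9.** *For all $r>0$ and $\theta,\theta'\in\mathcal T$, we have $\|p_{r,\theta'}-p_{r,\theta}\|_{L^2}\le C_r\|\theta'-\theta\|_*$.*

*Proof.* Let $f\in C^1([0,T];H^{-2})$ and $y=\int_0^Te^{(T-\tau)A}f(\tau)\,d\tau$. Integration by parts gives
$$Ay=e^{TA}f(0)-f(T)+\int_0^Te^{(T-\tau)A}f'(\tau)\,d\tau .$$
By (S1), it follows that
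$$\|y\|_{L^2}\le C_T\|f\|_{C^1([0,T];H^{-2})}.\tag{8}$$

Let $H=L_{\theta'}-L_\theta$, and let primes on $P$ and $p$ refer to $\theta'$. Split Duhamel's formula
$$P'_r-P_r=\int_0^rP'_{r-\tau}HP_\tau\,d\tau$$
at $\tau=r/2$. With the second space variable fixed at $y$, the part $\tau\ge r/2$ has kernel
$$\int_{r/2}^rP'_{r-\tau}\big[Hp_\tau(\cdot,y)\big]\,d\tau .$$
By (S2) and (8), its $L^2$ norm is at most $C\|\eta\|_{H^{-2}}$, uniformly in $y$.

The transpose of the other part is $\int_{r/2}^rP^\dagger_{r-\tau}H^\dagger P'^{\dagger}_\tau\,d\tau$. The same argument bounds its kernel by $C\|\eta^\dagger\|_{H^{-2}}$. ∎

Let $E_\theta(\ell)$ be the span of the root functions of $A_\theta$ whose eigenvalues have real part greater than $-\ell$. It is finite-dimensional.

**Lemma 10.** **(a)** *Suppose no eigenvalue of $A_{\theta_0}$ has real part $-\ell'$. Then for $\theta$ near $\theta_0$, the space $E_\theta(\ell')$ has a basis depending continuously on $\theta$ in $C^4$.*

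**(b)** *There is $\ell$ such that, for every $\theta\in\mathcal T$, both choices of $A_\theta$ and every $x$, the elements of $E_\theta(\ell)$ realize all 2-jets at $x$.*

*Proof.* (a) By (S1), the corresponding Riesz projection is given near $\theta_0$ by an integral over a fixed contour. It is continuous in $\theta$ as an operator $C^{2,1/2}\to C^{4,1/2}$, so its rank is locally constant. Apply it to a basis of $E_{\theta_0}(\ell')$.

(b) The span of all root functions is invariant under $e^{rA_\theta}$, which is bounded from $L^2$ to $C^2$. By (S4), the $C^2$-closure of this span contains the range of $e^{rA_\theta}$. By (S2), it therefore contains all smooth functions.

Compactness of $\mathbb T^d$ gives a suitable $\ell$ for each $\theta$. We may choose it with no eigenvalue on the line $\operatorname{Re}\lambda=-\ell$. By (a) it then works on a neighbourhood of $\theta$. Compactness of $\mathcal T$ finishes the proof. ∎

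### Proof of Theorem 3(a)

Eigenvalues with real part at least $-\ell$ lie in a fixed compact set. By (S1), a limit of eigenvalues is an eigenvalue of the limiting operator. So the regular set is open, and it is all of $\mathcal T$ when $t$ is small enough.

For density, move $\theta$ slightly towards $(I,0)$, so that all constraints become strict. Then multiply it by a scalar near $1$. This scales the spectrum, so all but countably many scalars give a regular parameter.

Injectivity on $\mathcal T_\beta$, and on $\mathcal T$ when $t<1/(2B)$, is Theorem 1(c).

The set $\mathcal T_{\rm rev}$ is closed, since reversibility means that $a^{-1}(b-\operatorname{div}a)$ is the gradient of a periodic function. Its elements have real spectrum, so they are regular. On this set $P_t$ determines the invariant law, and then determines $L$ by the spectral theorem. ∎

### Proof of Theorem 3(b)

Following [17], we apply Duhamel's formula to eigenfunctions. Following [3], we use finitely many of them at once. A Fredholm argument takes the place of self-adjointness.

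Fix a regular $\theta_0$. Choose $\ell'>\ell$ such that $A_{\theta_0}$ has no eigenvalue with real part in $[-\ell',-\ell)$.

For $\theta$ near $\theta_0$, let $\psi=\psi_\theta$ be the column of $n$ basis functions given by Lemma 10(a). Then $A_\theta\psi=\Gamma_\theta\psi$, where the $n\times n$ matrix $\Gamma_\theta$ is continuous in $\theta$.

On $(H^{-2})^n$, define
$$\mathcal A=A_{\theta'}-\Gamma_\theta,\qquad \mathcal I=\int_0^te^{r\mathcal A}\,dr .$$
With $H=A_{\theta'}-A_\theta$, Duhamel's formula gives
$$(e^{tA_{\theta'}}-e^{tA_\theta})\psi=\int_0^te^{(t-r)A_{\theta'}}e^{r\Gamma_\theta}H\psi\,dr=e^{t\Gamma_\theta}\,\mathcal I\,H\psi.\tag{9}$$
Fix $\omega$ large enough to lie in the resolvent set of $\mathcal A$, and put
$$\mathcal K=(\omega-\mathcal A)\mathcal I=I-e^{t\mathcal A}+\omega\mathcal I .$$
By (S1), $\mathcal K$ is a compact perturbation of the identity on $(H^{-2})^n$, and it is norm continuous in $(\theta,\theta')$.

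We claim that $\mathcal K$ is invertible at $\theta=\theta'=\theta_0$. Otherwise $\ker\mathcal K=\ker\mathcal I$ is nonzero, finite-dimensional and invariant under $e^{r\mathcal A}$. It then contains an eigenvector of $\mathcal A$.

The corresponding eigenvalue $\zeta$ satisfies $\int_0^te^{r\zeta}dr=0$, so it is a nonzero integer multiple of $2\pi i/t$. Triangularizing $\Gamma_{\theta_0}$ shows that $\zeta=\lambda'-\lambda$, where $\lambda,\lambda'$ are eigenvalues of $A_{\theta_0}$ and $\operatorname{Re}\lambda\ge-\ell$. Since $\operatorname{Re}\lambda'=\operatorname{Re}\lambda$, this contradicts regularity.

So $\mathcal K^{-1}$ is uniformly bounded for $\theta,\theta'$ near $\theta_0$. By (9),
$$\|H\psi\|_{H^{-2}}\le C\|\mathcal IH\psi\|_{L^2}\le C\|e^{tA_{\theta'}}-e^{tA_\theta}\|_{H^2\to L^2}.\tag{10}$$

Let $\mathcal J(x)$ be the matrix whose rows are the 2-jets at $x$ of the components of $\psi$. Then $H\psi$ equals $\mathcal J$ times the coefficient vector of $H$. By Lemma 10(b), $\mathcal J(x)$ is injective for every $x$. Its left inverse $(\mathcal J^*\mathcal J)^{-1}\mathcal J^*$ is bounded in $C^2$, uniformly for $\theta$ near $\theta_0$.

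Hence the right side of (10) bounds the $H^{-2}$ norm of the coefficients of $H$. Taking $A=L$ gives (2) for $\theta,\theta'$ near $\theta_0$. Taking also $A=L^\dagger$ gives the first inequality in (1) there.

By compactness of $K$, both inequalities hold whenever $\theta\in K$ and $\|\theta'-\theta\|_\infty<\delta$, for some $\delta>0$. The remaining pairs in $K\times\Theta$ form a compact set. On it, $\|P_{t,\theta'}-P_{t,\theta}\|_{H^2\to L^2}$ is continuous by Lemma 9 and positive by injectivity. It is therefore bounded below, and the inequalities extend to all pairs.

The second inequality in (1) is Lemma 9. ∎

## 5. Proof of Theorem 4

Write $(U_i,Y_i)$, $1\le i\le N$, for the observed transitions. Under both sampling schemes, the conditional density of $U_i$ given $U_1,\dots,U_{i-1}$ lies between two positive constants $c$ and $C$.

### 5.1 Estimating the transition density

Let $e_l(x)=e^{2\pi il\cdot x}$ and $[l]=\max(1,|l|_\infty)$ for $l\in\mathbb Z^d$. With $u_l=P_te_l$,
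$$p_t(x,y)=\sum_lu_l(x)e_{-l}(y).$$
Factor $P_t$ into three copies of $P_{t/3}$, acting as $H^{-s}\to L^2\to L^2\to H^{s+2}$. The outer factors are bounded by (S3). The middle one is Hilbert–Schmidt by (S2). Hence
$$\sum_l[l]^{2s}\|u_l\|^2_{H^{s+2}}\le C.\tag{11}$$

To exploit this mixed smoothness, we use the least squares method of [7] on a hyperbolic cross instead of a rectangle. Put
$$J=N^{1/(2s+d)},\qquad\gamma=\frac{2s+d}{2s+d+4},\qquad m_l=(J/[l])^\gamma .$$
Let $\mathcal G$ be the event that the empirical Gram matrix of $(e_k)_{|k|_\infty\le m_0}$ at the points $U_i$ is at least $(c/2)I$.

On $\mathcal G$ and for $[l]\le J$, let $\hat u_l$ minimize $\sum_i|e_l(Y_i)-u(U_i)|^2$ over $u\in\operatorname{span}\{e_k:|k|_\infty\le m_l\}$. In all other cases set $\hat u_l=0$. Define
$$\hat p(x,y)=\sum_l\hat u_l(x)e_{-l}(y).$$

*The Gram matrix.* Its size is $D\le CN^{d/(2s+d+4)}$. By the lower bound on the conditional densities, we may realize the $U_i$ so that $U_i=U_i'$ whenever $\xi_i=1$. Here the $\xi_i$ are Bernoulli$(c)$, the $U_i'$ are uniform, and all these variables are independent.

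Then $N$ times the Gram matrix dominates a sum of $N$ independent positive semidefinite matrices, each with mean $cI$ and norm at most $D$. The matrix Chernoff inequality [19, Theorem 1.1] gives
$$\mathbb P(\mathcal G^c)\le De^{-cN/(8D)}\le C/N .$$

*One regression.* Let $\tilde u_l$ be the Fourier truncation of $u_l$ at level $m_l$. On $\mathcal G$, the difference $\hat u_l-\tilde u_l$ is the sum of two least squares fits.

The first is the fit of the errors $\epsilon_i=e_l(Y_i)-u_l(U_i)$. For each $k$, the terms $\epsilon_ie_{-k}(U_i)$ are martingale differences with variance at most $1$. So the expected squared norm of this fit on $\mathcal G$ is at most $Cm_l^d/N$.

The second is the fit of $(u_l-\tilde u_l)(U_i)$. Its empirical norm is at most that of $u_l-\tilde u_l$. So its expected squared norm on $\mathcal G$ is at most $C\|u_l-\tilde u_l\|_{L^2}^2$.

Consequently, for $[l]\le J$,
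$$\mathbb E\big[\|\hat u_l-u_l\|_{L^2}^2\mathbf 1_{\mathcal G}\big]\le C\big(m_l^d/N+m_l^{-2(s+2)}\|u_l\|^2_{H^{s+2}}\big).\tag{12}$$

*Summation.* For $q\in\{0,2\}$, define a norm on kernels by $\|p\|_{(q)}^2=\sum_l[l]^{-2q}\|u_l\|_{L^2}^2$. Then $\|\cdot\|_{(0)}$ is the $L^2$ norm, and $\|\cdot\|_{(2)}$ dominates the operator norm $H^2\to L^2$ up to a constant.

By (11) and (12), $\mathbb E\|\hat p-p_t\|_{(q)}^2$ is at most a constant times
$$\frac{J^{\gamma d}}N\sum_{[l]\le J}[l]^{-2q-\gamma d}+\max_{[l]\le J}\,[l]^{-2(s+q)}\Big(\frac{[l]}J\Big)^{2\gamma(s+2)}+J^{-2(s+q)}+\frac1N .$$
We have $d-4<\gamma d<d$ and $s\le\gamma(s+2)\le s+2$.

For $q=0$, the sum is $O(J^{d-\gamma d})$ and the maximum is at most $J^{-2s}$. For $q=2$, the sum is $O(1)$ and the maximum is $J^{-2\gamma(s+2)}$. Therefore
$$\mathbb E\|\hat p-p_t\|_{(q)}^2\le C\delta_q^2,\qquad \delta_0=N^{-s/(2s+d)},\quad\delta_2=N^{-(s+2)/(2s+d+4)}.\tag{13}$$
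This proves (a).

### 5.2 Estimating the coefficients

Let $\hat\theta$ be a measurable minimizer, over the compact set $\Theta$, of the continuous function
$$\theta'\mapsto\delta_0^{-1}\|p_{t,\theta'}-\hat p\|_{(0)}+\delta_2^{-1}\|p_{t,\theta'}-\hat p\|_{(2)} .$$
By the triangle inequality, (13) also holds with $p_{t,\hat\theta}$ in place of $\hat p$. For $\theta\in K$, Theorem 3 then gives
$$\mathbb E\|\hat\theta-\theta\|_*^2\le C\delta_0^2,\qquad\mathbb E\|\hat\theta-\theta\|^2_{H^{-2}}\le C\delta_2^2 .$$
The first bound and Lemma 9 give the rate for $p_r$.

Since $\hat\theta-\theta$ is bounded in $H^s$, interpolation and Jensen's inequality turn the second bound into
$$\mathbb E\|\hat\theta-\theta\|_{H^{-j}}^2\le CN^{-2(s+j)/(2s+d+4)},\qquad j=0,1 .$$
The case $j=0$ proves (b).

For (d), let $K=\Theta$ be the closed set of reversible parameters $(fI,\nabla f)\in\mathcal T$. We have $\|f\|_{L^2}\le C(\|f\|_{H^{-1}}+\|\nabla f\|_{H^{-1}})$ for every $f$. So the case $j=1$ gives the upper bound in (d).

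### 5.3 Lower bounds

In the given open set, choose $\theta_0$ that satisfies the constraints of $\mathcal T$ strictly and is regular at lag $r$. For the reversible class and for (d), take $\theta_0=(I,0)$.

Fix a nonzero $\chi\in C_c^\infty((0,1)^d)$ and a large integer $J$. For $\omega\in\{0,1\}^{J^d}$, put
$$G=G_\omega=\sum_{k\in\{0,\dots,J-1\}^d}\omega_k\,\chi(Jx-k).$$
By the Varshamov–Gilbert bound [20, Lemma 2.9], there are at least $2^{J^d/8}$ patterns $\omega$, including $0$, at mutual Hamming distance at least $J^d/8$.

For small $\delta>0$, consider three families $\theta_\omega=\theta_0+(\dot a,\dot b)$.

1. **For $p_r$.** Take $\dot a=\delta J^{-s}G\,I$ and $\dot b=0$. Since $\|(fI,0)\|_*\asymp\|f\|_{L^2}$, the mutual $\|\cdot\|_*$-distances are of order $\delta J^{-s}$.

2. **For $b$ and $f$.** Take $\dot a=\dot fI$ and $\dot b=\nabla\dot f$, with $\dot f=\delta J^{-s-2}\partial_1G$. Then $\operatorname{div}\dot a=\dot b$, so $\|\theta_\omega-\theta_0\|_*\le C\delta J^{-s-2}$.

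3. **For $a$, when $d\ge2$.** Take $\dot b=0$, and let $\dot a$ be zero outside its upper left block
$$\delta J^{-s-2}\begin{pmatrix}\partial_2^2G&-\partial_1\partial_2G\\-\partial_1\partial_2G&\partial_1^2G\end{pmatrix}.$$
Then $\operatorname{div}\dot a=0$, so again $\|\theta_\omega-\theta_0\|_*\le C\delta J^{-s-2}$.

Each perturbation has $W^{s,\infty}$ norm at most $C\delta$. For small $\delta$, the parameters therefore stay in the given open set. When $\theta_0=(I,0)$, all three families are reversible.

In the three families, the targets $p_r$, $b$ and $a$ respectively are separated by $c\delta J^{-s}$ in $L^2$. For family 1 this follows from the local form of (1) at lag $r$, proved in Section 4. For families 2 and 3 it follows from the disjoint supports of the bumps. In family 2, the functions $f$ are separated by $c\delta J^{-s-1}$.

The transition densities are bounded below, and the densities of the $U_i$ are bounded above. The chain rule, the bound $\mathrm{KL}\le\chi^2$ and Lemma 9 give
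$$\mathrm{KL}(\mathbb P_{\theta_\omega},\mathbb P_{\theta_0})\le CN\|p_{t,\theta_\omega}-p_{t,\theta_0}\|_{L^2}^2\le CN\|\theta_\omega-\theta_0\|_*^2 .$$
Take $J=\lceil N^{1/(2s+d)}\rceil$ in family 1, and $J=\lceil N^{1/(2s+d+4)}\rceil$ in families 2 and 3. The divergence is then at most $C\delta^2J^d$.

For small $\delta$, this is less than one tenth of the logarithm of the number of hypotheses. By Fano's method [20, Theorem 2.5], every estimator has, under some hypothesis, an error of at least half the separation with probability bounded away from zero. This proves (c) and the lower bound in (d). ∎
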